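# The Arnold conjecture in characteristic $p$ from closed spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Abouzaid and Blumberg that the number of contractible orbits of a non-degenerate Hamiltonian on a closed symplectic manifold is at least the rank of each of its Morava $K$-theories. The proof constructs no Floer complex or flow category, and no curve is ever broken along a periodic orbit. A Lusternik–Schnirelmann argument on one moduli space of closed spheres shows that certain elements of the group ring of the symmetric group act nilpotently on the homology of powers of the manifold. If there were too few orbits, a Young symmetrizer would violate this.

## 1. Introduction

We state the result, and then deduce it from three propositions whose proofs make up the rest of the paper.

### 1.1. The bound on orbits

Throughout, $(M,\omega)$ is a closed symplectic manifold, $H\colon S^1\times M\to\mathbb R$ has only non-degenerate $1$-periodic orbits, and $N$ is the number of contractible ones. We fix a prime $p$.

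**Theorem 1.1** (Abouzaid–Blumberg [AB]). *For every $0\le n<\infty$, the rank of $K(n)_*(M)$ over $K(n)_*$ is at most $N$.*

For $n\geq1$, the Atiyah–Hirzebruch spectral sequence bounds this rank by $\dim H_*(M;\mathbb F_p)$. For $n=0$, where $K(0)=H\mathbb Q$, the universal coefficient theorem does the same. So it suffices to prove the following, which also gives the bound over every field of characteristic $p$.

**Theorem 1.2.** $\dim H_*(M;\mathbb F_p)\le N$.

From now on, homology and cohomology have coefficients in $\mathbb F_p$, and cohomology means sheaf cohomology.

*Remark 1.3.* Floer [F1] treated monotone manifolds, and the rational bound is due to Fukaya–Ono [FO] and Liu–Tian [LT]. After [AB], Bai–Xu [BX1, BX2] and Rezchikov [Re] proved integral refinements of Theorem 1.2. The proofs in [AB, BX1, BX2, Re] all construct a Floer homology. This requires Kuranishi charts with corners on all spaces of broken trajectories, compatible with products, together with coherent complex structures and coherent virtual chains. None of these appears below. In exchange, we obtain the numerical bound but neither a Floer theory nor the integral refinements.

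### 1.2. Reduction to a nilpotence statement

The symmetric group $\mathfrak S_m$ acts on $M^m$ and on the set of tuples $\mathbf i\in\{1,\dots,N\}^m$. The stabilizer of $\mathbf i$ is $\mathfrak S_{m_1}\times\dots\times\mathfrak S_{m_N}$, where $m_a$ counts the entries equal to $a$. Let $A_{\mathbf i}$ be the product of the corresponding alternating groups.

**Definition.** An element $e=\sum c_\sigma\sigma\in\mathbb F_p[\mathfrak S_m]$ is *$N$-null* if, for every $\mathbf i$, its coefficients sum to zero over each left coset of $A_{\mathbf i}$.

**Proposition 1.4.** *Every $N$-null element acts nilpotently on $H_*(M^m)$.*

**Proposition 1.5.** *For each $N\ge 0$ there are an integer $m$ and an $N$-null idempotent in $\mathbb F_p[\mathfrak S_m]$ which acts non-trivially on $(\mathbb F_p^{2N+1})^{\otimes m}$.*

*Proof of Theorem 1.2.* Suppose that $\dim H_{\rm even}(M)\ge 2N+1$. Then $H_*(M^m)$ contains $(\mathbb F_p^{2N+1})^{\otimes m}$, with $\mathfrak S_m$ permuting the factors without signs. A non-zero idempotent is not nilpotent, so the two propositions contradict each other. Hence $\dim H_{\rm even}(M)\le 2N$.

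Apply this inequality to $M^{2j}$ with the sum of $2j$ copies of $H$, which is non-degenerate and has $N^{2j}$ contractible orbits. Writing $b=\dim H_*(M)$, we get
$$\tfrac12 b^{2j}\le \tfrac12\big(b^{2j}+\chi(M)^{2j}\big)=\dim H_{\rm even}(M^{2j})\le 2N^{2j}.$$
Take $2j$-th roots and let $j\to\infty$. ∎

### 1.3. Reduction to closed spheres

The proof of Proposition 1.4 uses one fact about virtual classes, and that fact involves no Hamiltonian.

**Proposition 1.6.** *Let $(P,\Omega)$ be a symplectic manifold, possibly non-compact, with a tame almost complex structure. Let $\mathcal M$ be the space of stable genus $0$ holomorphic curves in $P$ with two marked points. Let $\mathcal R\subset\mathcal M$ be an open set of embedded smooth spheres whose linearized Cauchy–Riemann operators are surjective and complex linear. Suppose that the manifold $\mathcal R$ has dimension $\ell$, and give it the complex orientation. If $\zeta\in H^\ell_c(\mathcal R)$ maps to zero in $H^\ell_c(\mathcal M)$, then $\int_{\mathcal R}\zeta=0$.*

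Here is how it is used. Consider spheres in $M^m$ which solve Floer's equation on a long neck. Cut the neck along $k$ circles, and reglue at each by a permutation, weighted by its coefficient in $e$. With the Hamiltonian turned off, the resulting moduli space computes $e^k$. With the Hamiltonian turned on, an energy bound forces each curve to be close to some orbit $\mathbf i$ at some cut. Near that orbit, two permutations in one coset of $A_{\mathbf i}$ are joined by a path of local symmetries of the equation, so their contributions cancel. Cup products with supports assemble these local cancellations into the identity $e^k=0$ on homology.

*Remark 1.7.* Using one moduli space with a long neck, together with Lusternik–Schnirelmann theory, goes back to the cuplength estimates of Hofer [Ho] and Floer [F2]; see also [HP]. The cancellation resembles the exchange of tails in the Lindström–Gessel–Viennot lemma [GV]. The idempotent is the one introduced by Jeff Smith for the periodicity theorem [Ra, Appendix C], and the last step above is the familiar tensor power trick.

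For closed targets, Proposition 1.6 is essentially contained in the work of Abouzaid, McLean and Smith [AMS]. We need open targets, so we include a proof, following their construction and Cheng's duality [Ch]. The use of Morava $K$-theory to handle isotropy is the idea of [AB]. To our knowledge, what is new is Proposition 1.4, its proof, and its use to bound Betti numbers.

### 1.4. Outline of the paper

Section 2 proves Proposition 1.5. Sections 3 and 4 prove Proposition 1.4, assuming Proposition 1.6. Sections 5 and 6, which are independent of Part I, prove Proposition 1.6. Besides textbook material, we quote Gromov compactness [MS], the gluing theorem for *regular closed* curves (Theorem 5.3), and two facts from equivariant homotopy theory (Section 6.1).

# Part I. Permutations and Floer's equation

## 2. The idempotent

We use standard facts about Young symmetrizers [FH, Lectures 4 and 6].

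*Proof of Proposition 1.5.* Let $\lambda$ be the Young diagram with rows of lengths $(p-1)j$ for $j=2N+1,\dots,2,1$, and let $m$ be its size. Take the box in column $c$ of the row of length $(p-1)j$, and define $i$ by $(p-1)(i-1)<c\le(p-1)i$. Its hook length is
$$p(j-i)+\big((p-1)i-c+1\big),$$
and the second term lies between $1$ and $p-1$. So the product $h$ of all hook lengths is prime to $p$. The Young symmetrizer satisfies $c_\lambda^2=hc_\lambda$, hence $e=c_\lambda/h$ is an idempotent of $\mathbb Z_{(p)}[\mathfrak S_m]$.

Since $\lambda$ has $2N+1$ rows, $e$ acts non-trivially on $(\mathbb Q^{2N+1})^{\otimes m}$. Its image in $(\mathbb Z_{(p)}^{2N+1})^{\otimes m}$ is therefore a non-zero direct summand, and remains non-zero modulo $p$.

It remains to show that $e$ annihilates $\mathbb Q[\mathfrak S_m/A_{\mathbf i}]$; applying it to the identity coset then shows that the coset sums vanish. This module is a sum of representations induced from $\prod_a\mathfrak S_{m_a}$, with each factor acting trivially or by the sign. By Pieri's rule, the diagram of any irreducible constituent is built by successively adding $N$ horizontal or vertical strips. A strip contains at most one diagonal box, so the diagram has at most $N$ of these. But $\lambda$ contains the box $(N+1,N+1)$. Thus $\lambda$ does not occur, and $c_\lambda$ annihilates every other irreducible representation. ∎

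## 3. A target with cuts

### 3.1. Symmetries near the orbits

Our convention is $\omega(X_H,\cdot)=dH$, so that $\partial_t+X_H$ spans the kernel of $\omega+d(H\,dt)$. Let $x_1,\dots,x_N$ be the contractible orbits. Let $W=\mathbb C^{\dim M/2}$, and let $\vartheta$ be the radial primitive of its symplectic form.

**Lemma 3.1.** *After a perturbation of $H$ which leaves the contractible orbits unchanged, there are loops of Darboux charts centred at $x_i(t)$, defined on the ball of some radius $2r$ in $W$ and with disjoint images in $S^1\times M$, in which*
$$\omega+d(H\,dt)=d(\vartheta+q_{i,t}\,dt)$$
*for quadratic forms $q_{i,t}$ on $W$.*

*Proof.* The bundle $x_i^*TM$ is symplectically trivial, so loops of Darboux charts exist. In such charts the identity holds for some functions $q_{i,t}$ vanishing at $0$. The origin is a critical point of $q_{i,t}$ because $x_i$ is an orbit. Subtract from $H$ the difference between $q_{i,t}$ and its quadratic Taylor polynomial, cut off at scale $\varepsilon$. This changes $X_H$ by $O(\varepsilon)$ in the $C^1$ norm on $M$, and each $x_i$ remains an orbit. For small $\varepsilon$, non-degeneracy implies that no new contractible orbit appears. Now choose $r$ small. ∎

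Shrinking $r$, choose compatible almost complex structures $J_t$ which are standard in these charts. Let $\mathbf M=M^m$, with the sum Hamiltonian $\mathbf H$, the product form (still denoted $\omega$), and the product structures (still denoted $J_t$). The contractible orbits of $\mathbf H$ are indexed by the tuples $\mathbf i$.

The round ball of radius $\varrho\le 2r$ in $W^m=W\otimes\mathbb R^m$ defines an open *tube* $T_{\mathbf i}(\varrho)\subset S^1\times\mathbf M$. Tubes with different labels are disjoint, and $\sigma T_{\mathbf i}(\varrho)=T_{\sigma\mathbf i}(\varrho)$. The connected group
$$SO_{\mathbf i}=SO(m_1)\times\dots\times SO(m_N)\supset A_{\mathbf i}$$
acts on $T_{\mathbf i}(2r)$ by mixing the factors which carry the same label. It preserves the radius, $J_t$, and the sum of the primitives $\vartheta+q_{i,t}\,dt$, because the $q_{i,t}$ are quadratic. It therefore preserves Floer's equation
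$$\partial_su+J_t(\partial_tu-X_{\mathbf H})=0 \tag{3.1}$$
and the energy density $|\partial_su|^2$. This symmetry is the essential use of non-degeneracy.

**Lemma 3.2.** *There is $\delta>0$ with the following properties. Every non-constant $J_t$-holomorphic sphere in $\mathbf M$ has area at least $\delta$. If a solution of (3.1) on $(s_0-\frac12,s_0+\frac12)\times S^1$ has contractible loops and energy less than $\delta$, then the graph of $u(s_0,\cdot)$ lies in some $T_{\mathbf i}(r)$.*

*Proof.* The first property is standard [MS]. A sequence of solutions whose energy tends to zero cannot bubble. So a subsequence converges in $C^\infty_{\rm loc}$ to a solution independent of $s$, which is a contractible orbit. ∎

Set $E_0=2\max|\mathbf H|$, and fix an integer $k$ with $k\delta>E_0$.

### 3.2. A surface of gluing maps

Let $\Lambda$ be the graph with vertex set $\mathfrak S_m$ and the following edges. For each $\mathbf i$, and each pair of distinct elements in the same left coset of $A_{\mathbf i}$, there is one edge joining them, labelled $\mathbf i$. Let $\Lambda_{\mathbf i}$ consist of all vertices and the edges labelled $\mathbf i$. Its components are the cosets of $A_{\mathbf i}$. Hence:
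$$\text{an $N$-null element, viewed as a $0$-cycle, vanishes in every } H_0(\Lambda_{\mathbf i}). \tag{3.2}$$

Thicken $\Lambda$ to an open Riemann surface $Y$, made of disjoint open discs $Y_\sigma$ around the vertices and disjoint open bands along the edges. The two outer thirds of a band are its intersections with the discs. Let $Y_{\mathbf i}$ be the union of all the discs and of the bands labelled $\mathbf i$.

To $y\in Y$ we assign a partially defined map $g_y$ of $S^1\times\mathbf M$.

- For $y\in Y_\sigma$, let $g_y=\sigma$, defined everywhere.
- For an edge labelled $\mathbf i$ from $\sigma$ to $\sigma'$, choose a smooth path $\rho$ in $SO_{\mathbf i}$ from $1$ to $\sigma^{-1}\sigma'$, parametrized by the length of the band and constant on the outer thirds. For $y$ in the closed middle third, let $g_y=\sigma\circ\rho(y)$, defined only on $T_{\mathbf i}(2r)$.

These maps form a diffeomorphism between two open subsets of $Y\times S^1\times\mathbf M$. Each $g_y$ preserves $J_t$ and $\omega+d(\mathbf H\,dt)$.

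### 3.3. The target

Write $S^2=(\mathbb R\times S^1)\cup\{\pm\infty\}$, with coordinates $(s,t)$. Define the complex manifold
$$B=\Big\{(y,\tau)\in Y^k\times\mathbb C:\ \operatorname{Re}\tau>1,\ \text{ or every } y_j \text{ lies in a disc } Y_\sigma\Big\}.$$
Cut $B\times S^2\times\mathbf M$ along the hypersurfaces $s=4j$, for $1\le j\le k$. Reglue the left bank of the $j$-th cut to the right bank by $g_{y_j}$, and delete the points of the two banks at which $g_{y_j}$ or its inverse is undefined. Using $s$ as collar coordinate, we obtain a Hausdorff manifold $P$ without boundary, which submerses onto an open subset of $B\times S^2$.

Let $\beta(s,\tau)=\beta_0(s)\beta_1(\operatorname{Re}\tau)$, where both factors are smooth and take values in $[0,1]$. We require that $\beta_0$ vanishes outside $[1,4k+3]$, equals $1$ on $[2,4k+2]$, and is monotone on the two remaining intervals. We require that $\beta_1$ vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Choose compatible structures $J^c_t$ on $M$, for $c\in[0,1]$, with $J^1_t=J_t$ and with $J^0_t$ independent of $t$.

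On each fibre of $P\to B$, define $J$ to be the product of copies of $J^\beta_t$ on $T\mathbf M$, and set
$$J\partial_s=\partial_t+\beta X_{\mathbf H}.$$
This is compatible with the regluing: permutations preserve it for all $\beta$, and the other maps $g_y$ occur only where $\beta=1$. Choose a horizontal distribution for $P\to B$, equal to the obvious one where $\operatorname{Re}\tau\le0$. It extends $J$ to $P$ so that the projection to $B$ is holomorphic. Since $B$ contains no non-constant holomorphic sphere, every genus $0$ curve in $P$ lies in a fibre.

There is a closed form $\Omega_0$ on $P$ whose restriction to each fibre is $\omega+d(\beta\mathbf H\,dt)$. Indeed, this formula defines a closed form on each side of a cut. On a collar of the cut the two forms differ by $d\eta$. Here $\eta$ vanishes over the discs, and over a band it is the difference between the primitive of Lemma 3.1 and its pullback under the gluing map. Since $\eta$ restricts to zero on the fibres, patching with a partition of unity does not change the fibrewise restriction.

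For large $\kappa$, the form $\Omega_0+\kappa\,\mathrm{vol}_{S^2}$ tames $J$ on all fibres. By Thurston's argument, adding a large multiple of a Kähler form from $B$ gives a symplectic form taming $J$ on any given relatively compact open subset of $P$.

### 3.4. The moduli space

Suppose that $y_j\in Y_{\mathbf i}$. We say that a point of $P$ with $|s-4j|\le 1$ lies in the *$\mathbf i$-tube at the $j$-th cut* if its coordinates in $S^1\times\mathbf M$ lie in $T_{\mathbf i}(r)$ when $s\le 4j$, and in $g_{y_j}T_{\mathbf i}(r)$ when $s\ge4j$. The *closed* tube is defined in the same way from the closure of $T_{\mathbf i}(r)$.

Let $C_j\subset P$ be the closed set of points with $y_j\in\Lambda$ which satisfy the following condition:

> if $y_j$ is interior to an edge labelled $\mathbf i$ and $|s-4j|<1$, then the point lies in the closed $\mathbf i$-tube at the $j$-th cut.

Define
$$P_c=\big\{y\in(\mathfrak S_m)^k,\ \tau\in[-1,2]\big\}\ \cup\ \big(\{\tau=2\}\cap C_1\cap\dots\cap C_k\big).$$
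This set is compact. Indeed, over a vertex nothing was deleted from the cut, and over an edge the points near the cut are confined to radius $r$, whereas only points outside the tube of radius $2r$ were deleted. Fix a relatively compact open neighbourhood $P_0$ of $P_c$, with a taming form as above.

Let $\mathcal M$ be the space of stable genus $0$ curves in $P_0$ with two marked points $z_\pm$, which have degree one over $S^2$ and $\Omega_0$-area zero. It is open and closed in the space of all such two-pointed stable curves in $P_0$. The coordinates $y_j$ and $\tau$ are continuous functions on $\mathcal M$. All curves in $\mathcal M$ have the same area for the taming form. By Gromov compactness, those contained in $P_c$ form a compact set $\mathcal Z\subset\mathcal M$.

A curve in $\mathcal M$ consists of a section over $S^2$, and of spheres in the fibres over points of $S^2$. Between the cuts, the section is the graph of a solution of
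$$\partial_su+J^\beta_t(\partial_tu-\beta X_{\mathbf H})=0,$$
and $\Omega_0$ restricts on it to $(|\partial_su|^2+\partial_s\beta\,\mathbf H)\,ds\wedge dt$. Since the total $\Omega_0$-area is zero,
$$\int|\partial_su|^2+\sum(\text{areas of fibre spheres})=-\int\partial_s\beta\;\mathbf H\ \le\ E_0. \tag{3.3}$$

Where $\operatorname{Re}\tau<0$, the middle term vanishes. There $P$ is a disjoint union, over $(\sigma_1,\dots,\sigma_k)$, of almost complex products
$$Y_{\sigma_1}\times\dots\times Y_{\sigma_k}\times\{\operatorname{Re}\tau<0\}\times S^2\times\mathbf M,$$
and the curves are the constant sections. A section with value $x$ at $-\infty$ has value $\sigma_k\cdots\sigma_1x$ at $+\infty$. Its linearized operator is the standard $\bar\partial$ on the sum of $TS^2$ and a trivial bundle. Hence
$$\mathcal R=\{\operatorname{Re}\tau<0,\ \text{smooth domain}\}\subset\mathcal M$$
satisfies the hypotheses of Proposition 1.6. It is parametrized by $(y,\tau,x,z_-,z_+)$, and has dimension $\ell=2k+\dim\mathbf M+6$.

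## 4. Nilpotence

### 4.1. Every curve is near an orbit at some cut

Let $\mathcal Z_j\subset\mathcal M$ be the closed set of curves contained in $C_j$. Let $\mathcal U_{j,\mathbf i}$ be the open set of curves with $y_j\in Y_{\mathbf i}$ whose part over $|s-4j|\le1$ lies in the $\mathbf i$-tube at the $j$-th cut. For fixed $j$ these sets are pairwise disjoint; let $\mathcal U_j$ be their union. By definition,
$$\mathcal U_{j,\mathbf i}\cap\{y_j\in\Lambda_{\mathbf i}\}\subset\mathcal Z_j. \tag{4.1}$$

**Lemma 4.1.** *The set $\{\tau=2\}\cap\bigcap_j(\mathcal Z_j\setminus\mathcal U_j)$ is empty.*

*Proof.* Take a curve with $\tau=2$ which lies in every $\mathcal Z_j$. All loops of its section are contractible. This holds before the first cut because of the cap at $-\infty$. It persists across each cut, because the gluing map is either a permutation or takes values in a tube.

By (3.3) and the choice of $k$, there is $j$ such that the energy over $|s-4j|<2$, including fibre spheres, is less than $\delta$. There are then no non-constant fibre spheres over this region.

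If $y_j$ is a vertex, undo the permutation to get a solution of (3.1) on $|s-4j|<2$. By Lemma 3.2, each of its loops with $|s-4j|\le1$ lies in some $T_{\mathbf i}(r)$. By continuity the label is constant, so the curve lies in $\mathcal U_{j,\mathbf i}$.

If $y_j$ is interior to an edge labelled $\mathbf i$, the curve lies in the closed $\mathbf i$-tube over $|s-4j|<1$. We may therefore undo $g_{y_j}$ on this region. Apply Lemma 3.2 to the resulting solution when $|s_0-4j|\le\frac12$, and to the solution on one side of the cut when $\frac12\le|s_0-4j|\le1$. Each of these loops lies in an open tube, which by disjointness must be the $\mathbf i$-tube. So the curve again lies in $\mathcal U_{j,\mathbf i}$. ∎

### 4.2. The cup product

We write $H^*_C$ for cohomology with supports in a closed set $C$. Supports intersect under cup products. For an open set $U$ there is an exact sequence
$$H^*_{C\setminus U}(\mathcal M)\to H^*_C(\mathcal M)\to H^*_{C\cap U}(U). \tag{4.2}$$

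Fix an $N$-null element $e=\sum c_\sigma\sigma$. Duality on $Y$ gives $H^2_{\Lambda'}(Y)\cong H_0(\Lambda')$ for every subgraph $\Lambda'$. So $e$ defines a class in $H^2(Y)$ supported on the vertices. Let $\xi_j$ be its pullback under $y_j$, which is supported on $\{y_j\in\mathfrak S_m\}\subset\mathcal Z_j$.

**Lemma 4.2.** *The image of $\xi_j$ in $H^2_{\mathcal Z_j}(\mathcal M)$ lifts to $H^2_{\mathcal Z_j\setminus\mathcal U_j}(\mathcal M)$.*

*Proof.* By (4.1), its restriction to $\mathcal U_{j,\mathbf i}$ is pulled back from the image of $e$ in $H^2_{\Lambda_{\mathbf i}}(Y)$. This image is zero by (3.2). The sets $\mathcal U_{j,\mathbf i}$ are disjoint, so the restriction to $\mathcal U_j$ vanishes. Apply (4.2). ∎

*Proof of Proposition 1.4.* Let $\alpha_\pm\in H^*(\mathbf M)$ have complementary degrees. Near the pole $\pm\infty$, the manifold $P$ is the product of $B$, a disc, and $\mathbf M$. Multiplying $\alpha_\pm$ by the point class of the disc gives a class $\hat\alpha_\pm$ on $P$, supported over that pole. For $c\in\{-1,2\}$, let $[c]\in H^2_{\{c\}}(\mathbb C)$ be the point class, and set
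$$\zeta_c=\tau^*[c]\cup\xi_1\cup\dots\cup\xi_k\cup\mathrm{ev}_-^*\hat\alpha_-\cup\mathrm{ev}_+^*\hat\alpha_+ .$$
Both classes have degree $\ell$ and are supported in the compact set $\mathcal Z$.

The two point classes agree in $H^2_{[-1,2]}(\mathbb C)$, and $\mathcal Z$ contains all curves with $y\in(\mathfrak S_m)^k$ and $\tau\in[-1,2]$. So $\zeta_{-1}=\zeta_2$ in $H^\ell_{\mathcal Z}(\mathcal M)$.

Next regard $\zeta_2$ as supported on $\{\tau=2\}\cap\bigcap_j\mathcal Z_j\subset\mathcal Z$. By Lemma 4.2 it lifts to a class supported on the set of Lemma 4.1, which is empty. Hence $\zeta_{-1}$ vanishes in $H^\ell_c(\mathcal M)$.

The support of $\zeta_{-1}$ is a compact subset of $\mathcal R$, consisting of one copy of $\mathbf M$ for each $(\sigma_1,\dots,\sigma_k)$. Proposition 1.6 gives
$$0=\int_{\mathcal R}\zeta_{-1}=\sum_{\sigma_1,\dots,\sigma_k}c_{\sigma_1}\cdots c_{\sigma_k}\int_{\mathbf M}\alpha_-\cup(\sigma_k\cdots\sigma_1)^*\alpha_+=\int_{\mathbf M}\alpha_-\cup(e^k)^*\alpha_+ .$$
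By Poincaré duality, $e^k$ acts by zero on $H^*(\mathbf M)$, and therefore on $H_*(\mathbf M)$. ∎

### 4.3. Signpost: what remains

The Hamiltonian plays no further role. The space $\mathcal M$ was not required to be regular anywhere outside $\mathcal R$. Sphere bubbles, including multiple covers, are dealt with entirely by Proposition 1.6.

# Part II. Virtual classes for closed spheres

## 5. A global chart

We now use the notation of Proposition 1.6. The space $\mathcal M$ is locally compact, so $\zeta$ already vanishes in $H^\ell_c(\mathcal O)$ for some relatively compact open set $\mathcal O$ containing its support.

Replace $P$ by the interior of a compact submanifold with boundary containing all curves of $\overline{\mathcal O}$ in its interior. Taming is an open condition, so after perturbing and rescaling $\Omega$ we may assume that it is integral. The homology class of a curve is locally constant. Treating each class separately, we may assume that all curves under consideration have one class, of area $d\geq1$. We replace $\mathcal R$ by $\mathcal R\cap\mathcal O$, which we may assume non-empty.

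**Proposition 5.1.** *There exist:*

1. *a compact connected Lie group $G$ with Lie algebra $\mathfrak g$, and an invariant open subset $\mathcal U$ of a real representation $R$, on which all stabilizers are finite;*
2. *an equivariant vector bundle $E\to\mathcal U$ with a continuous equivariant section $\mathfrak s$, such that $\mathfrak s^{-1}(0)/G\cong\mathcal O$;*
3. *an equivariant stable complex structure on the virtual bundle $R-\mathfrak g-E$, which has rank $\ell$.*

*Near the preimage of $\mathcal R$, the action is free and $\mathfrak s$ is topologically transverse to zero. The induced orientation of $\mathcal R$ is the complex one, up to an overall sign.*

The construction is that of [AMS, Section 6], with a few shortcuts.

### 5.1. Framings

On a nodal curve of genus $0$, a line bundle is determined by its degrees on the components. If these are non-negative with sum $d$, it is globally generated, with $h^0=d+1$ and $h^1=0$.

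Let $\mathcal F\subset\overline{\mathcal M}_{0,2}(\mathbb P^d,d)$ be the open set of maps $\phi$ whose image spans $\mathbb P^d$. Such a map is given by a complete linear system. It embeds each non-constant component, and distinct non-constant components have distinct images. So $\phi$ has no automorphisms, and $\mathcal F$ is a complex manifold carrying a universal curve [FP, Theorem 2].

Let $\mathcal N$ be the space of stable maps $(u,\phi)$ to $P\times\mathbb P^d$ such that $u$ has the given class, $\phi\in\mathcal F$, and $\deg\phi=\int u^*\Omega$ on each component. These conditions are open. Set $G_{\mathbb C}=PGL_{d+1}(\mathbb C)$ and $G=PU(d+1)$. The map $\mathcal N\to\mathcal M$ forgetting $\phi$ is onto the curves of the given class. Its fibres are the $G_{\mathbb C}$-orbits, and the stabilizer of $(u,\phi)$ is the finite group $\operatorname{Aut}(u)$.

**Lemma 5.2.** *The map $\mathcal N\to\mathcal M$ is open, and $G_{\mathbb C}$ acts properly on $\mathcal N$.*

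*Proof.* Suppose that $u_a\to u$ and $(u,\phi)\in\mathcal N$. The domains of the $u_a$ are fibres of a versal deformation of the domain of $u$. The bundle $\phi^*\mathcal O(1)$ extends over this deformation, and so do its sections because $h^1=0$. This gives lifts $(u_a,\phi_a)\to(u,\phi)$, which proves openness.

Suppose that both $(u_a,\phi_a)$ and $(u_a,g_a\phi_a)$ converge in $\mathcal N$. A subsequence of the stable maps $(u_a,\phi_a,g_a\phi_a)$ converges to some $(u,\phi,\phi')$. Forgetting $\phi'$ or $\phi$ and stabilizing recovers the two given limits. So $\phi$ and $\phi'$ both span $\mathbb P^d$, and both have degree $\int u^*\Omega$ on each component. Hence $\phi'=g\phi$ for some $g\in G_{\mathbb C}$.

Let $g_\infty$ be a limit of matrices of norm one representing the $g_a$. Every point in the image of $\phi$ is an eigenline of $g^{-1}g_\infty$. This image is connected and spans, so $g^{-1}g_\infty$ is a non-zero scalar. Thus a subsequence of the $g_a$ converges to $g$. ∎

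Choose a compactly supported continuous function $\chi\ge0$ on $\mathcal N$ which is positive somewhere on each orbit over $\overline{\mathcal O}$. Restrict $\mathcal N$ to the open union of the orbits on which $\chi$ is not identically zero. By properness,
$$\Pi(\nu)=\int_{SL_{d+1}(\mathbb C)}\chi(g^{-1}\nu)\,gg^*\,dg$$
is a continuous positive definite matrix, and $\Pi(g\nu)=g\Pi(\nu)g^*$. Let $h(\nu)\in i\mathfrak g$ be the trace-free part of $\log\Pi(\nu)$. The map $(\nu,\xi)\mapsto e^{\xi/2}\nu$ is a homeomorphism
$$h^{-1}(0)\times i\mathfrak g\cong\mathcal N, \tag{5.1}$$
under which $h$ is the second projection. Moreover, $h^{-1}(0)/G=\mathcal N/G_{\mathbb C}$. Let $\mathcal S$ be the part of $h^{-1}(0)$ over $\mathcal O$. Then $\mathcal S/G\cong\mathcal O$, and $\overline{\mathcal S}$ is compact.

### 5.2. The gluing theorem

A *rel-$C^\infty$ manifold* over $\mathcal F$ is a space with charts which are open subsets of $\mathbb R^c\times\mathcal F$. The transition maps are required to be smooth along the fibres, with all fibrewise derivatives continuous. We use the gluing theorem in the following form [Sw, Theorems 3.5 and 3.6], [HS, Theorem 2.19]; see also [Pa, Appendix B].

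**Theorem 5.3.** *Let $Q$ be an almost complex manifold, and let $(C_b)_{b\in\mathcal F}$ be a flat analytic family of nodal curves over a complex manifold. Among pairs $(b,f)$ with $f\colon C_b\to Q$ holomorphic in a given class, those whose linearized operator $D_f$ is surjective form an open subset $\operatorname{Reg}(Q)$. It is a Hausdorff rel-$C^\infty$ manifold over $\mathcal F$, with vertical tangent spaces $\ker D_f$, and it represents the functor of rel-$C^\infty$ families of such maps.*

By the universal property, symmetries of the target and of the family act by rel-$C^\infty$ maps.

We will use Gromov's shearing trick. If $v$ is a complex antilinear map between complex vector spaces, then
$$(\xi,\xi')\mapsto(J\xi+v(\xi'),\,J\xi') \tag{5.2}$$
is a complex structure on their sum. For a sheared almost complex structure of this form, a map $(u,\phi)$ is holomorphic exactly when $\phi$ is holomorphic and $\bar\partial u=\frac12Jv\circ d\phi$.

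For $t\in[0,1]$, let $D^t_f$ be the complex linear part of $D_f$ plus $t$ times its antilinear part.

**Lemma 5.4.** *The triples $(b,f,t)$ for which both $D_f$ and $D^t_f$ are surjective form an open set, over which the spaces $\ker D^t_f$ form a vector bundle.*

*Proof.* In terms of a complex connection $\nabla$ on $TQ$, we have $D^t_f\xi=(\nabla\xi)^{0,1}+L_t(\xi)\circ df$. Here $L_t$ is a tensor on $Q$ whose values $L_t(\xi)$ are antilinear. The connection defines an almost complex structure on $TQ\times\mathbb C$. Shear it by $2JL_{\operatorname{Re}t}(\xi)$, where $t$ is the coordinate on $\mathbb C$.

The holomorphic maps to this target are the triples $(f,\xi,t)$ with $f$ holomorphic, $t$ constant and $D_f^{\operatorname{Re}t}\xi=0$. Along $\xi=0$, the linearization is $D_f\oplus D_f^{\operatorname{Re}t}\oplus\bar\partial$. Apply Theorem 5.3. The desired bundle is the $(-1)$-eigenbundle of the involution $\xi\mapsto-\xi$, acting on the vertical tangent bundle along $\xi=0$. ∎

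### 5.3. Thickening

Let $V$ be a finite-dimensional $G$-invariant complex space of smooth sections of $\operatorname{Hom}^{0,1}(T\mathbb P^d,TP)$ over $P\times\mathbb P^d$. Let $Q=P\times\mathbb P^d\times V$, with the product structure sheared by $v\in V$ as in (5.2). We send $(u,\phi)\in\mathcal N$ to the pair $(b,f)$ with $b=\phi\in\mathcal F$ and $f=(u,\phi,0)$. At such a point,
$$D^t_f(\xi,\xi',w)=\big(D^t_u\xi-\tfrac12Jw\circ d\phi,\ \bar\partial\xi',\ \bar\partial w\big). \tag{5.3}$$

**Lemma 5.5.** *For suitable $V$, the operator (5.3) is surjective at all points of $\overline{\mathcal S}\times[0,1]$.*

*Proof.* The last two components are surjective in genus $0$. So we need the forms $v\circ d\phi$, for $v\in V$, to span the cokernel of $D^t_u$.

The constant components form genus $0$ trees on which $D_u^t$ is the standard $\bar\partial$. Hence the cokernel is spanned by forms on the non-constant components, and by density we may take their supports to avoid any finite set. Away from a finite set, $\phi$ embeds the union of these components. So each such form equals $v\circ d\phi$ for some smooth section $v$.

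By the Peter–Weyl theorem, sections lying in finite-dimensional invariant subspaces are dense. Thus some $V$ works at any given $(u,\phi)$, for a given $t$ and for $t=1$. By Lemma 5.4 it works nearby. Enlarging $V$ preserves surjectivity, so compactness completes the proof. ∎

*Proof of Proposition 5.1.* Let $(b,(u,\phi',v))\in\operatorname{Reg}(Q)$ be close to $\overline{\mathcal S}$, and let $\phi_b\colon C_b\to\mathbb P^d$ be the map represented by $b$. Then $\phi'$ spans $\mathbb P^d$ and has the same degrees as $\phi_b$. So $\phi'=\exp(\gamma)\phi_b$ for a unique small $\gamma\in\mathfrak g_{\mathbb C}$. Near $\overline{\mathcal S}$, the equations $\gamma=0$ and $v=0$ cut out $\mathcal N$.

Extend $h$ continuously and equivariantly, using Tietze's theorem and averaging. We obtain an invariant open neighbourhood $\mathcal T\subset\operatorname{Reg}(Q)$ of $\mathcal S$, with finite stabilizers, on which $\mathcal S$ is the zero set of
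$$(\gamma,v,h)\colon\mathcal T\to\mathfrak g_{\mathbb C}\oplus V\oplus i\mathfrak g .$$
After shrinking $\mathcal T$, Lemmas 5.4 and 5.5 identify its vertical tangent bundle $T^v$ equivariantly with the complex bundle $\ker D^0_f$.

We next replace $\mathcal T$ by an open subset of a representation. A partition of unity gives a rel-$C^\infty$ map $\iota$ from an invariant neighbourhood of $\overline{\mathcal S}$ to a Euclidean space, which embeds each fibre over $\mathcal F$. Consider the equivariant map $x\mapsto(g\mapsto\iota(g^{-1}x))$, and project it to a large finite-dimensional subrepresentation of functions on $G$. As in the Mostow–Palais theorem, the result still embeds each fibre near $\overline{\mathcal S}$. Similarly, embed a neighbourhood of the image of $\overline{\mathcal S}$ in $\mathcal F$ into a second representation. Let $R$ be the sum of the two.

The inverse function theorem with parameters provides a fibrewise tubular neighbourhood. Combine it with a tubular neighbourhood of the embedded part of $\mathcal F$. After shrinking $\mathcal T$, this identifies an invariant open set $\mathcal U\subset R$ with a neighbourhood of the zero section of a bundle $\nu\to\mathcal T$, where $\nu\oplus T\mathcal F\oplus T^v\cong R$.

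Let $E$ be the pullback to $\mathcal U$ of $\nu\oplus\mathfrak g_{\mathbb C}\oplus V\oplus i\mathfrak g$. Let $\mathfrak s$ be the tautological section of $\nu$ together with $(\gamma,v,h)$. Its zero set is $\mathcal S$, and
$$R-\mathfrak g-E\cong T\mathcal F+T^v-V-2\mathfrak g_{\mathbb C}$$
is stably complex. Its rank is $\operatorname{ind}D_u-2=\ell$.

Finally, consider a point over $\mathcal R$. Its stabilizer is trivial. The operator $D_u$ is surjective and complex linear, so the homotopy $D^t_f$ is constant, and $(\gamma,v)$ is a fibrewise submersion with complex linear derivative. It therefore cuts out $\mathcal N$ transversely, with its complex orientation. Over $\mathcal R$, the space $\mathcal N$ is a principal $G_{\mathbb C}$-bundle whose projection has complex linear derivative. By (5.1), $h$ cuts out $\mathcal S$ transversely in $\mathcal N$, and the induced orientation of $\mathcal S/G$ is the complex one up to a universal sign. ∎

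## 6. Integration

### 6.1. Finite stabilizers and Morava $K$-theory

Choose $n$ with $2p^n-2>\dim R$, and let $K=K(n)$. It is complex oriented, with coefficients $\mathbb F_p[v_n^{\pm1}]$ and $|v_n|=2p^n-2$. We quote two results.

- **Tate vanishing** [GS, Theorem 1.1]. For a finite group $\Gamma$, the $\Gamma$-spectrum $t_\Gamma K=\widetilde{E}\Gamma\wedge F(E\Gamma_+,K)$ is contractible.
- **The Adams isomorphism** [LMS, II.7]. For a $G$-spectrum $Z$, there is a natural isomorphism $\pi^G_*(EG_+\wedge Z)\cong\pi_*((\Sigma^{\mathfrak g}Z)_{hG})$. It takes the Pontryagin–Thom class of a free $G$-manifold to that of its quotient.

The following is the argument of [Ch].

**Lemma 6.1.** *Let $Z$ be the desuspension by $R$ of a based $G$-complex with finite stabilizers away from the basepoint. There is a natural homomorphism*
$$\mu\colon\pi_0^G(Z)\to K_0\big((\Sigma^{\mathfrak g}Z)_{hG}\big).$$
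*When the action is free, it is the Adams isomorphism followed by the Hurewicz map.*

*Proof.* For finite $\Gamma\subset G$, we have $G/\Gamma_+\wedge t_GK\simeq G_+\wedge_\Gamma t_\Gamma K\simeq *$. By induction over cells, $Z\wedge t_GK\simeq*$. Hence the middle arrow below is an isomorphism:
$$\pi^G_0(Z)\to\pi_0^G\big(Z\wedge F(EG_+,K)\big)\leftarrow\pi_0^G\big(EG_+\wedge Z\wedge F(EG_+,K)\big)\leftarrow\pi_0^G(EG_+\wedge Z\wedge K).$$
So is the last arrow, because $K\to F(EG_+,K)$ is an underlying equivalence. Define $\mu$ by inverting these two arrows and applying the Adams isomorphism. In the free case $EG_+\wedge Z\simeq Z$, which gives the last assertion. ∎

### 6.2. The virtual class

*Proof of Proposition 1.6.* Take the chart of Proposition 5.1. The quotient $\mathcal W=\mathcal U/G$ is triangulable, has dimension at most $\dim R$, and contains $\mathcal O$ as a closed subset. By the choice of $n$, the Atiyah–Hirzebruch spectral sequence gives a natural isomorphism $K_\ell\cong H_\ell$ on pairs of open subsets of $\mathcal W$.

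Call such a pair $(\mathcal W',\mathcal W'')$ *admissible* if its *core* $\mathcal O\cap(\mathcal W'\setminus\mathcal W'')$ is compact. Let $\mathcal U'$, $\mathcal U''$ and $C$ be the preimages in $\mathcal U$ of the pair and of its core. Outside $C$, a point of $\mathcal U'$ either lies in $\mathcal U''$ or has $\mathfrak s\ne0$. The collapse map and $\mathfrak s$ therefore give equivariant maps
$$S^R\to\mathcal U'/(\mathcal U'\setminus C)\to E|_{\mathcal U'}\big/\big((E|_{\mathcal U'}\setminus0)\cup E|_{\mathcal U''}\big),$$
where quotients denote mapping cones.

Desuspend by $R$ and apply Lemma 6.1. The Thom isomorphism for the stably complex bundle $E+\mathfrak g-R$ turns the result into a class in $K_\ell(\mathcal U'_{hG},\mathcal U''_{hG})$. Projecting to the quotient, we obtain
$$[\mathcal O]\in K_\ell(\mathcal W',\mathcal W'')\cong H_\ell(\mathcal W',\mathcal W'').$$
By naturality, these classes are compatible with an inclusion of admissible pairs whenever the smaller pair contains the core of the larger one.

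By tautness [Sp, Section 6.6], $H^\ell_c(\mathcal O)$ is the direct limit of the groups $H^\ell(\mathcal W',\mathcal W'')$ over admissible pairs with $\mathcal O\subset\mathcal W'$. Evaluation on $[\mathcal O]$ thus defines a homomorphism
$$I\colon H^\ell_c(\mathcal O)\to\mathbb F_p .$$

The image of $\zeta$ is represented on a pair whose core lies in $\mathcal R$. We may compute $I(\zeta)$ after shrinking $\mathcal W'$ to a neighbourhood of this core on which the action is free and $\mathfrak s$ is transverse. There, by Lemma 6.1, $[\mathcal O]$ is the fundamental class of the manifold $\mathcal U'/G$ capped with the pullback of the Thom class of $E/G$. By Proposition 5.1, this is the fundamental class of $\mathcal R$, up to an overall sign. So $I(\zeta)=\pm\int_{\mathcal R}\zeta$. Since $\zeta$ vanishes in $H^\ell_c(\mathcal O)$, the integral is zero. ∎
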